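\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gq}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{remark}
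\newtheorem*{rmk}{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Canonical reduction of stabilisers in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be an algebraic stack with an adequate moduli space, for
example the quotient stack of the semistable locus of a reductive
group action over a field or over $\Z$. We construct a canonical
sequence of saturated blow-ups which leaves the properly stable locus
unchanged and makes all stabilisers finite. This extends the reduction
of stabilisers of Kirwan and Edidin--Rydh, which requires linear
reductivity, to positive and mixed characteristic. The centres need
not be smooth. We show that a version with smooth centres, even for
$\SL_2$ acting on smooth affine varieties, would imply resolution of
singularities of affine varieties in characteristic $p$.
\end{abstract}

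\maketitle

\section{Introduction and statement of results}\label{intro}

\begin{notation}
By a {\em stack} we mean an algebraic stack with affine diagonal which
is of finite type over some excellent ring, such as a field or $\Z$.
A {\em geometric point} of a stack $\X$ is a morphism
$x\colon\Spec K\to\X$ with $K$ an algebraically closed field. Its
stabiliser $G_x$ is an affine group scheme over $K$, possibly
non-reduced. We write $G_x^\circ$ for the identity component and put
$H_x=(G_x^\circ)_{\rm red}$. For a coherent sheaf $\M$ on $\X$ the
fibre $\M(x)=x^*\M$ is a finite-dimensional $G_x$-module. A property of
geometric points which is insensitive to extension of $K$ will be
regarded as a property of points of the topological space $|\X|$. For
$z\in|\X|$ we let $\overline z$ be the closure of $z$ with its reduced
structure. The closed set of all points with $\dim G_x>e$ is denoted by
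$\X_{>e}$. If a split torus acts on a module $M$, then $M_{\ne0}$
stands for the sum of the weight spaces of non-zero weight.
\end{notation}

\subsection{}\label{kirwan}
Let a reductive group $G$ act linearly on a smooth complex projective
variety $P$, and suppose that the set $P^s$ of (properly) stable points
is non-empty. The quotient $P^{ss}\gq G$ compactifies the orbit space
$P^s/G$, but over the boundary distinct orbits are identified and
stabilisers of positive dimension occur. Kirwan \cite{Kir} showed how
to remove these. One blows up the set of semistable points whose
stabiliser has the largest dimension, discards the points which have
become unstable, and repeats. After finitely many steps every
semistable point is stable. Thus $[P^s/G]$ is open and dense in a
canonical proper stack with finite stabilisers. The semistable locus of
an equivariant blow-up was studied further by Reichstein \cite{Rei}.

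\subsection{}\label{history}
Edidin and Rydh \cite{ER} extended Kirwan's construction to stacks,
possibly singular, which have a {\em good} moduli space. They
introduced the {\em saturated blow-up}, which combines blowing up with
discarding the unstable points; see Subsection~\ref{sat}. Variants
adapted to Donaldson--Thomas theory and to derived stacks are given in
\cite{Sav} and \cite{HRS}, and a non-reductive analogue due to Rydh is
announced in \cite{CM}.

The theorem of \cite{ER} is valid over any base. However, the closed
points of a stack with a good moduli space have linearly reductive
stabilisers, and in characteristic $p>0$ this forces $G_x^\circ$ to be
diagonalisable. So the theorem does not apply to an action of $\SL_2$
with a semistable fixed point, nor to semistable bundles of rank $2$
and degree $0$ on a curve. By the theorems of Haboush \cite{Hab} and
Seshadri \cite{Ses2}, quotients by reductive groups nevertheless exist
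in all characteristics. They are the basic examples of Alper's {\em
adequate} moduli spaces \cite{Al}. In this generality one can make
stabilisers finite by passing from $P$ to its product with the flag
variety, as in \cite{Ses1}, but this increases the dimension of the
quotient. To our knowledge it has remained open whether the birational
reduction of stabilisers extends to adequate moduli spaces, or even to
quotients by reductive groups in characteristic $p$.

There are two obstacles. First, the known proofs use Luna's slice
theorem \cite{Lu}, or its version for stacks \cite{AHR1}, to reduce to
the neighbourhood of a fixed point. The analogue of that version for
reductive stabilisers in characteristic $p$ is stated as a conjecture
in the recent survey \cite{AHL}. Secondly, the scheme structure on the
centre matters, and the usual one is defined locally as the fixed point
scheme of $H_x$. In characteristic $p$ the group $H_x$ need not be
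normal in $G_x$, and then its fixed point scheme need not be
$G_x$-stable.

\subsection{}\label{main}
Our main result removes the hypothesis of linear reductivity.

\begin{theorem}
Let $\pi\colon\X\to Y$ be an adequate moduli space of a stack $\X$, and
let $e\ge0$ be an integer. Put $Y^\circ=Y\setminus\pi(\X_{>e})$ and
$\X^\circ=\pi^{-1}(Y^\circ)$. There is a canonical sequence of
saturated blow-ups
$$\widetilde\X=\X_n\longrightarrow\cdots\longrightarrow\X_1
\longrightarrow\X_0=\X,$$
with centres $\cC_i\subset\X_i$ and adequate moduli spaces
$\pi_i\colon\X_i\to Y_i$, such that the following hold.
\begin{enumerate}[{\em (i)}]
\item The support of $\cC_i$ is the set of points of $\X_i$ whose
stabiliser has maximal dimension.
\item If a geometric point $x'$ of $\X_{i+1}$ lies over a point $x$ of
$\cC_i$, then $G_{x'}$ is a proper closed subgroup scheme of $G_x$. If
$H_x$ is normal in $G_x$, then $\dim G_{x'}<\dim G_x$.
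\item All stabilisers of $\widetilde\X$ have dimension at most $e$. If
$e=0$, then $\widetilde\X$ has finite inertia and coarse moduli space
$Y_n$.
\item The morphism $\widetilde\X\to\X$ is an isomorphism over
$\X^\circ$, and the preimage of $\X^\circ$ is the complement of an
effective Cartier divisor. The morphisms $Y_{i+1}\to Y_i$ are
projective, and are isomorphisms over $Y^\circ$.
\item Let $Y'\to Y$ be a flat morphism such that $\X\times_YY'$ is a
stack in our sense. The sequence for $\X\times_YY'$ is obtained from
that for $\X$ by base change, omitting the steps whose centre becomes
empty.
\end{enumerate}
\end{theorem}

For $e=0$ the substack $\X^\circ$ is the properly stable locus. Larger
values of $e$ allow for generic stabilisers of positive dimension; for
moduli of sheaves one takes $e=1$. We do not assume that $\X$ is
reduced, or that it is locally a quotient stack. Over an algebraically
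closed field of characteristic zero our centres are those of Kirwan
and Edidin--Rydh; see Remark~\ref{fixed}.

\subsection{}\label{git}
In the language of geometric invariant theory the case $e=0$ reads as
follows.

\begin{corollary}
Let $\Lambda$ be an excellent ring, let $G$ be a reductive group scheme
over $\Lambda$, and let $P$ be a projective $\Lambda$-scheme with a
$G$-action and an ample $G$-linearised line bundle. There is a
canonical quasi-projective $G$-scheme $\widetilde P$ over $P^{ss}$,
containing $P^s$ as the complement of an effective Cartier divisor,
such that $[\widetilde P/G]$ is proper over $\Lambda$ and has finite
stabilisers and a projective coarse moduli space. Its formation
commutes with flat extension of the excellent ring $\Lambda$.
\end{corollary}

In particular, if the action in Subsection~\ref{kirwan} comes from a
flat projective scheme over $\Z$, then Kirwan's stack extends
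canonically to a flat proper stack over $\Z$ with finite stabilisers.
No prime has to be inverted.

\subsection{}\label{smooth}
For smooth $\X$ the theorems of Kirwan and Edidin--Rydh also assert
that the centres are smooth, so that $\widetilde\X$ is smooth.
Theorem~\ref{main} makes no such assertion. Indeed, Fogarty and Norman
\cite{FN} showed that smoothness of fixed point schemes characterises
linear reductivity. One might still hope to replace each of our
blow-ups by several with smooth centres. Our second result shows that
this is at least as hard as resolution of singularities.

\begin{theorem}
Let $k$ be an algebraically closed field of characteristic $p>0$ and
let $G=\SL_2$. Let $Q$ be a smooth affine variety over $k$ and let
$\ff\subset k[Q]$ be a non-zero ideal. There is a smooth affine
$G$-variety $V$ with a stable point such that the following hold.
\begin{enumerate}[{\em (i)}]
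\item The fixed point scheme $V^G$ is isomorphic to $\Spec k[Q]/\ff$.
\item Let $V_n\to\cdots\to V_0=V$ be a sequence of saturated blow-ups
whose centres are smooth closed subschemes of the fixed loci $V_i^G$,
and suppose that $V_n^G=\emptyset$. Then there is a sequence of
blow-ups $Q_n\to\cdots\to Q_0=Q$, with smooth centres lying over the
zero set of $\ff$, such that $\ff\cO_{Q_n}$ is invertible. If $\ff$ is
prime, then $\Spec k[Q]/\ff$ has a resolution of singularities.
\end{enumerate}
\end{theorem}

Any sequence of saturated blow-ups which makes the stabilisers of $V$
finite, and whose centres are smooth and lie in the locus of maximal
stabiliser dimension, begins with a sequence as in (ii).

\subsection{}\label{method}
In the linearly reductive case, blowing up the fixed point scheme
reduces stabilisers because its conormal spaces have no trivial
quotient; cf.\ \cite{ER}. We turn this property into a definition. Let
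$Z$ be the set of points whose stabiliser has maximal dimension. Call a
coherent sheaf $\M$ {\em moving} if, for every $x$ in $Z$, the
$G_x$-module $\M(x)$ has no non-zero quotient on which $H_x$ acts
trivially. Our centre is defined by the largest moving ideal of
$\cO_\X$.

The difficulty is to show that this ideal vanishes only on $Z$; at
first sight it could be zero. We prove that removing $H_x$-trivial
quotients one after another is a finite process. For this it is enough
to have a flat slice which is equivariant for a maximal torus of the
stabiliser, and such slices are provided by a theorem of Alper, Hall,
Halpern-Leistner and Rydh \cite{AHHR}. An infinite process would give a
formal family of orbits whose intersections with the slice are fixed
pointwise by the torus. Since a maximal torus of a connected reductive
group is its own centraliser, a dimension count forces these orbits
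into $Z$, and noetherian induction applies.

Section~\ref{adequate} collects what we need about adequate moduli
spaces. The slices are studied in Section~\ref{slices}, and the largest
moving subsheaf is constructed in Section~\ref{moving}.
Theorem~\ref{main} and Corollary~\ref{git} are proved in
Section~\ref{reduction}, and Theorem~\ref{smooth} in
Section~\ref{resolution}.

\section{Adequate moduli spaces}\label{adequate}

The material in this section is due to Alper \cite{Al} and to Edidin
and Rydh \cite{ER}.

\subsection{}\label{alper}
A quasi-compact and quasi-separated morphism $\pi\colon\X\to Y$ to an
algebraic space is an {\em adequate moduli space} if
$\cO_Y\to\pi_*\cO_\X$ is an isomorphism and the following holds: for
every surjection $\cA\to\cA'$ of quasi-coherent $\cO_\X$-algebras,
every section of $\pi_*\cA'$ over an affine \'etale $Y$-scheme has a
power which lifts to $\pi_*\cA$. In the situation of
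Corollary~\ref{git} the morphism $[P^{ss}/G]\to P^{ss}\gq G$ is an
adequate moduli space.

\begin{theorem}{\em (Cf.\ \cite[Main Theorem, \S8 and \S9]{Al})}
Let $\X$ be a stack of finite type over $\Lambda$ with adequate moduli
space $\pi\colon\X\to Y$.
\begin{enumerate}[{\em (i)}]
\item The space $Y$ is of finite type over $\Lambda$. The morphism
$\pi$ is surjective and universally closed, and each of its geometric
fibres has exactly one closed point.
\item Every flat base change of $\pi$ is an adequate moduli space. So
is the morphism $\Spec_\X\cA\to\Spec_Y\pi_*\cA$, for every
quasi-coherent algebra $\cA$.
\item If $x$ is the closed point of a geometric fibre, then $H_x$ is
reductive.
\item If all stabilisers are finite, then $\X$ has finite inertia, and
$\pi$ is separated and is the coarse moduli space of $\X$.
\end{enumerate}
\end{theorem}

The identification in (iv) uses the uniqueness of adequate moduli
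spaces; see also \cite[\S3]{AHR2}.

\subsection{}\label{Z}
From here to the end of Section~\ref{moving} we fix an adequate moduli
space $\pi\colon\X\to Y$ and an integer $d\ge1$ such that
$\X_{>d}=\emptyset$. We let $Z=\X_{>d-1}$, the closed set of points
whose stabiliser has dimension $d$.

\begin{lemma}
The set $Z$ meets each geometric fibre of $\pi$ in at most one point,
and $H_x$ is reductive for all $x$ in $Z$.
\end{lemma}
\begin{proof}
A geometric point $x$ defines a locally closed substack $BG_x$ of its
geometric fibre, of dimension $-\dim G_x$. The boundary of this
substack has smaller dimension, so its points have stabilisers of
larger dimension. If $x$ lies in $Z$, the boundary is therefore empty.
Now apply parts (i) and (iii) of Theorem~\ref{alper}.
\end{proof}

A connected reductive group is generated by the conjugates of a maximal
torus. Hence, for $x$ in $Z$, the group $H_x$ acts trivially on a
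module as soon as one of its maximal tori does. We shall use this
repeatedly.

\subsection{}\label{sat}
Let $\cC\subset\X$ be a closed substack with ideal $\I$, and put
$\cR=\bigoplus_{n\ge0}\I^n$. The {\em saturated blow-up} $\X'$ of $\X$
with centre $\cC$ is the open substack of $\Bl_\cC\X=\Proj_\X\cR$
consisting of the points at which $\cO(n)$ is generated, for some
$n>0$, by a local section of $\pi_*\I^n$; see
\cite[Definition~3.2]{ER}. The morphism $\X'\to\X$ is representable by
schemes, separated and of finite type. The next lemma is proved in
\cite[\S3]{ER} for good moduli spaces, and it is noted there that the
construction of the moduli space carries over to the adequate case.

\begin{lemma}
The stack $\X'$ has the adequate moduli space $Y'=\Proj_Y\pi_*\cR$,
which is projective over $Y$. The formation of $\X'$ and $Y'$ commutes
with flat base change on $Y$. The morphisms $\X'\to\X$ and $Y'\to Y$
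are isomorphisms over $Y\setminus\pi(\cC)$, and the preimage of
$\pi(\cC)$ in $\X'$ is the support of the exceptional divisor.
\end{lemma}
\begin{proof}
Since $\pi_*$ commutes with flat base change, so do both
constructions, and we may assume that $Y$ is affine. By parts (i) and
(ii) of Theorem~\ref{alper}, the graded algebra $S=\Gamma(\X,\cR)$ is
finitely generated. The stack $\X'$ is covered by the open substacks
$\Spec_\X\cR_{(f)}$, with $f\in S$ homogeneous of positive degree.
These are the preimages of the standard open sets $\Spec S_{(f)}$ of
$Y'$, which are their adequate moduli spaces by
Theorem~\ref{alper}(ii).

Over $Y\setminus\pi(\cC)$ we have $\I=\cO_\X$, so nothing changes
there. Finally, every $f$ as above is a function on $Y$ vanishing on
$\pi(\cC)$. Away from the exceptional divisor it generates $\cO(n)$
only where it is non-zero as a function. Thus a point of $\X'$ outside
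the exceptional divisor does not lie over $\pi(\cC)$.
\end{proof}

\section{A substitute for Luna's slice theorem}\label{slices}

\subsection{}\label{local}
Let $z\in Z$. We first localise so that $z$ becomes closed. Choose a
point above $\pi(z)$ in an affine \'etale $Y$-scheme and let $\Lambda$
be its local ring, which is excellent. The projection
$\X\times_Y\Spec\Lambda\to\X$ is flat and preserves stabilisers. The
preimage of $\overline z$ is reduced and non-empty, and lies over the
closed point of $\Spec\Lambda$. By Lemma~\ref{Z} it has a single point.
It is therefore the residual gerbe of a closed point.

For the rest of this section we assume accordingly that
$Y=\Spec\Lambda$ with $\Lambda$ an excellent local ring, and that
$z\in Z$ is a closed point, with residual gerbe $\cG=\overline z$.

\subsection{}\label{chart}
Recall that a morphism is {\em syntomic} if it is flat and locally of
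finite presentation and its fibres are local complete intersections.
The relative dimension of a representable syntomic morphism is locally
constant on the source. We need the following special case of the
results of \cite{AHHR}.

\begin{theorem}{\em (\cite[Theorems 1.3(2) and 1.5]{AHHR})}
Let $\Y$ be a stack and $\Y_0$ a closed substack with the resolution
property. Let $\W_0$ be the classifying stack of a split torus over a
field, and let $f_0\colon\W_0\to\Y_0$ be syntomic. Then there is a
syntomic morphism $\W\to\Y$, with $\W$ affine over some $B\GL_n$, whose
restriction to $\Y_0$ is $f_0$. Moreover, a morphism from $\W$ to a
stack which is representable on $\W_0$ becomes affine after replacing
$\W$ by a suitable \'etale neighbourhood of $\W_0$.
\end{theorem}

\begin{lemma}
There exist a split torus $T$, an affine $\Lambda$-scheme $U$ of finite
type with an action of $T$, and a syntomic morphism
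$\varphi\colon U\to\X$ factoring through $[U/T]$, such that the
following hold.
\begin{enumerate}[{\em (i)}]
\item The scheme $\varphi^{-1}(\cG)$ is a single reduced $T$-fixed
point $u=\Spec k$, with $k$ finite over the residue field of $\Lambda$.
\item The induced homomorphism identifies $T_k$ with a maximal torus of
the stabiliser of $\varphi(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a suitable finite extension $k$ of the residue field of $\Lambda$,
the gerbe $\cG$ has a $k$-point whose stabiliser contains a split torus
$T_k$ which is geometrically maximal. This gives a morphism
$BT_k\to\cG\times BT$. It is syntomic, because finite field extensions
and group schemes of finite type over a field are syntomic. Every
coherent sheaf on $\cG\times BT$ is locally free, so the theorem
applies with $\Y=\X\times BT$. We obtain a syntomic morphism
$\W\to\X\times BT$ with $\W\times_\X\cG=BT_k$, and we may assume that
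$\W\to BT$ is affine. Then $\W=[U/T]$ with $U$ affine, and
$\varphi\colon U\to\X$ is a base change of $\W\to\X\times BT$.
\end{proof}

\subsection{}\label{groupoid}
Put $R=U\times_\X U$, an affine scheme of finite type over $\Lambda$.
Its points are the triples $(v,w,\alpha)$, where $v,w$ are points of
$U$ and $\alpha\colon\varphi(w)\to\varphi(v)$ is an isomorphism. Let
$s,t\colon R\to U$ be the projections to $v$ and $w$ respectively, and
let $\varepsilon(v)=(v,v,{\rm id})$. Since $\varphi$ factors through
$[U/T]$, the torus $T$ acts diagonally on $R$, and $s$, $t$ and
$\varepsilon$ are equivariant. Each point $v$ of the fixed point scheme
$U^T$ comes with a homomorphism $\rho_v\colon T\to G_{\varphi(v)}$. For
$v,w$ in $U^T$ and $\sigma$ in $T$ we have
\begin{equation}\label{action}
\sigma\cdot(v,w,\alpha)=
\big(v,\,w,\,\rho_v(\sigma)\,\alpha\,\rho_w(\sigma)^{-1}\big).
\end{equation}

For a geometric point $v\colon\Spec K\to U$ let $F_v$ be the fibre of
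$s$ over $v$. We regard $t$ as a morphism of $K$-schemes from $F_v$ to
$U_K=U\otimes_\Lambda K$. Its image is the intersection of the slice
with the orbit of $\varphi(v)$. Its non-empty fibres are torsors under
$G_{\varphi(v)}$, and the fibre through $\varepsilon(v)$ is
$G_{\varphi(v)}$ itself. If $v$ lies in $U^T$, then $T$ acts on $F_v$.

\begin{proposition}
There is an open neighbourhood $\Omega$ of $u$ in $U^T$ such that, for
every geometric point $v\colon\Spec K\to\Omega$, the following hold.
\begin{enumerate}[{\em (i)}]
\item The scheme $F_v$ has dimension $d$ at $\varepsilon(v)$.
\item The group $\rho_v(T)$ is a maximal torus of $G_{\varphi(v)}$.
\item The set $t(F_v)\cap\Omega_K$ is finite.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Omega$ be the set of points $v$ of $U^T$ such that (i) holds, the
kernel of $\rho_v$ is finite, and
\begin{equation}\label{small}
\dim_{\varepsilon(v)}F_v^T\le\dim T.
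\end{equation}
The first condition is open because $\varphi$ is syntomic. The other
two are open by semicontinuity of fibre dimension
\cite[13.1.3]{EGA}, as $F_v^T$ is the fibre of $s\colon R^T\to U^T$.

Suppose that $v$ lies over $u$. By Lemma~\ref{chart}(i) the set
$t(F_v)$ is finite, so near $\varepsilon(v)$ the scheme $F_v$ coincides
as a set with $G_{\varphi(v)}$. By (\ref{action}), $F_v^T$ coincides
there with the centraliser of a maximal torus. This centraliser has
dimension $\dim T$, since $H_{\varphi(v)}$ is reductive. Hence
$u\in\Omega$.

Now let $v$ be any geometric point of $\Omega$. The centraliser of
$\rho_v(T)$ in $G_{\varphi(v)}$ is a subscheme of $F_v^T$ through
$\varepsilon(v)$. By (\ref{small}) its dimension is at most
$\dim T=\dim\rho_v(T)$, which proves (ii).

In proving (iii) we may enlarge $K$ and assume it uncountable. Call
two $K$-points $w,w'$ of $\Omega_K$ {\em equivalent} if some
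isomorphism $\varphi(w')\to\varphi(w)$ carries $\rho_{w'}$ to $\rho_w$.
We claim that the equivalence classes are finite. By (\ref{action}),
the class of $w$ is the image of the $K$-points of
$$\Phi=F_w^T\cap t^{-1}(\Omega_K)$$
under $t$. If $(w,w',\alpha)$ is a $K$-point of $\Phi$, then
composition with $\alpha$ is a $T$-equivariant isomorphism
$F_{w'}\to F_w$ which takes $\varepsilon(w')$ to this point. So
(\ref{small}) for $w'$ gives $\dim\Phi\le\dim T$. On the other hand,
$\rho_w(T)$ acts freely on $\Phi$ by composition and preserves the
fibres of $t$. Thus these fibres have dimension at least $\dim T$ at
every point. It follows that $t$ is constant on each irreducible
component of $\Phi$, and the claim is proved.

Let $w$ be a $K$-point of $t(F_v)\cap\Omega_K$. By (ii) and the
conjugacy of maximal tori, there is an isomorphism
$\varphi(w)\to\varphi(v)$ which carries $\rho_w$ to a homomorphism
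$T\to\rho_v(T)$. There are only countably many such homomorphisms, and
two points giving the same one are equivalent. Hence the constructible
set $t(F_v)\cap\Omega_K$ has countably many $K$-points. As $K$ is
uncountable, it is finite.
\end{proof}

\section{The largest moving subsheaf}\label{moving}

\subsection{}\label{spread}
We return to the general setting of Subsection~\ref{Z}. A coherent
sheaf $\M$ is {\em moving at} a geometric point $x$ of $Z$ if $\M(x)$
has no non-zero quotient $G_x$-module on which $H_x$ acts trivially.
Equivalently, $\M(x)$ is generated as a $G_x$-module by
$\M(x)_{\ne0}$, the weights being taken with respect to a maximal torus
of $G_x$. This depends only on the image of $x$ in $Z$. We say that
$\M$ is {\em moving} if it is moving at every point of $Z$. Quotients
of moving sheaves are moving.

\begin{lemma}
If $\M$ is moving at $z\in Z$, then it is moving at every point of a
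non-empty open subset of $\overline z$.
\end{lemma}
\begin{proof}
Choose a dominant morphism of finite type $B\to\overline z$ from an
integral affine scheme, and let $G\to B$ be the stabiliser group
scheme. After a finite extension of the function field, and after
shrinking $B$, we have a split torus $T$ and a homomorphism $T_B\to G$
whose geometric generic fibre is the inclusion of a maximal torus. We
may also assume that the weight spaces of the pull-back $M$ of $\M$ are
free. Matrix coefficients define a linear map
$$\psi\colon M^*\longrightarrow\Hom(M_{\ne0},\cO(G)).$$
At a geometric point $b$ of $B$, the kernel of $\psi(b)$ is the
annihilator of the $G_b$-submodule generated by $M_{\ne0}(b)$. Hence
$\psi$ is injective at the generic point. Also, $\M$ is moving at every
$b$ for which $\psi(b)$ is injective, since $T$ maps into $H_b$.

In an algebra of finite type over a field, the ideals of finite
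codimension have zero intersection. So $\psi$ remains generically
injective if the generic fibre of $\cO(G)$ is replaced by a suitable
finite-dimensional quotient. After shrinking $B$, this quotient extends
to a homomorphism $\cO(G)\to D$ with $D$ free of finite rank over
$\cO(B)$. The resulting map $M^*\to\Hom(M_{\ne0},D)$ of finite free
modules is injective on the fibres over a dense open subset of $B$. The
image of this subset in $\overline z$ is constructible and contains
$z$, so it contains a non-empty open set.
\end{proof}

\subsection{}\label{elem}
Let $z\in Z$ and let $x\colon\Spec K\to\X$ be a geometric point over
$z$. The morphism $\Spec K\to\overline z$ is flat. We call a coherent
sheaf $\N$ on $\X$ {\em elementary at $z$} if it is annihilated by the
ideal of $\overline z$, the adjunction map $\N\to x_*x^*\N$ is
injective, and $H_x$ acts trivially on $\N(x)$. These conditions do not
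depend on the choice of $x$. If $\N\ne0$, they imply that $\N(x)\ne0$.

\begin{lemma}
Let $z\in Z$.
\begin{enumerate}[{\em (i)}]
\item A coherent sheaf $\M$ which is not moving at $z$ has a non-zero
quotient which is elementary at $z$.
\item Let $\N$ be elementary at $z$. Let $Y'\to Y$ be as in
Theorem~{\em\ref{main}(v)}, and let $f\colon\X\times_YY'\to\X$ be the
projection. Then no non-zero coherent subsheaf of $f^*\N$ is moving at
all points of $f^{-1}(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $i\colon\cG\to\X$ be the residual gerbe of $z$ and $\kappa$ its
residue field. There is a finite extension $k/\kappa$ such that the
pull-back of $\M$ to $\cG_k$ has a non-zero quotient $\cF$ on whose
geometric fibres the reduced connected stabilisers act trivially. Let
$g\colon\cG_k\to\cG$ be the projection. A composition series of
$k\otimes_\kappa K$ gives a filtration of the $G_x$-module
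$(g_*\cF)(x)$ whose quotients are geometric fibres of $\cF$. So a
maximal torus of $H_x$ acts trivially on $(g_*\cF)(x)$, and hence so
does $H_x$.

Let $\N$ be the image of the non-zero map $\M\to i_*g_*\cF$ obtained by
adjunction. It is annihilated by the ideal of $\overline z$. Since
$\cG\to\overline z$ is a flat quasi-compact monomorphism, $i^*\N$ is a
subsheaf of $g_*\cF$ and $\N\to i_*i^*\N$ is injective. As
$\Spec K\to\cG$ is faithfully flat, $\N$ is elementary at $z$.

(ii) Put $B=\Spec K\times_YY'$ and let
$x'\colon B\to f^{-1}(\overline z)$ be the base change of $x$, a flat
morphism. By flat base change, $f^*\N\to x'_*x'^*f^*\N$ is injective.
So for a non-zero coherent subsheaf $\cF\subset f^*\N$, the sheaf
$x'^*\cF$ is a non-zero subsheaf of finite type of
$\N(x)\otimes_K\cO_B$. The stabiliser of $x'$ is $G_x\times B$, and
$H_x\times B$ acts trivially on this subsheaf. By Nakayama's lemma
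$x'^*\cF$ has a non-zero fibre at some geometric point of $B$, and
$\cF$ is not moving there.
\end{proof}

\subsection{}\label{key}
The following proposition is the heart of the paper.

\begin{proposition}
Let $z\in Z$, and let $\M=\M_0\supset\M_1\supset\cdots$ be an infinite
chain of coherent sheaves in which every $\M_n/\M_{n+1}$ is non-zero
and elementary at $z$. Then there is a point $\eta\in Z$, with
$\eta\ne z$ and $z\in\overline\eta$, at which $\M$ is not moving.
\end{proposition}
\begin{proof}
The localisation of Subsection~\ref{local} is flat and preserves
stabilisers, and the preimage of $\overline z$ is a residual gerbe. We
may therefore assume that we are in the situation of
Section~\ref{slices}, and we use the notation of that section. Write
$U=\Spec A$, let $\m\subset A$ be the ideal of $u$, and let
$\widehat A$ be the $\m$-adic completion of $A$.

The sheaves $\varphi^*\M_n$ correspond to $T$-equivariant $A$-modules
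$M=M_0\supset M_1\supset\cdots$. By Lemma~\ref{chart}, each
$M_n/M_{n+1}$ is a non-zero vector space over $A/\m$ on which $T$ acts
trivially. Hence $M/M_n$ is supported at $u$, has finite length at
least $n$, and has only the weight zero. Consequently
\begin{equation}\label{inside}
M':=A\cdot M_{\ne0}\ \subset\ M_n\qquad\mbox{for all }n.
\end{equation}
The ideal $\mathfrak a=A\cdot A_{\ne0}$ defines $U^T$, and
$\mathfrak aM\subset M'$.

Put $\widehat M_n=M_n\otimes_A\widehat A$ and
$N=\widehat M_0/\bigcap_n\widehat M_n$, and let $N_n$ be the image of
$\widehat M_n$ in $N$. The finite $\widehat A$-module $N$ surjects onto
every $M/M_n$, so it has infinite length. Its support therefore
contains a prime $\mathfrak p\ne\m\widehat A$. Let $K$ be an algebraic
closure of the residue field of $\mathfrak p$, let
$v\colon\Spec K\to U$ be the resulting point, and put $y=\varphi(v)$.
The image $\eta\in|\X|$ of $y$ specialises to $z$, and $\eta\ne z$
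because $\varphi^{-1}(\cG)=\{u\}$. Since $\mathfrak aN=0$, the point
$v$ lies in $U^T$. It specialises to $u$, so it lies in $\Omega$. We
also have a surjection
$$\lambda\colon\ \M(y)=M\otimes_AK\ \longrightarrow\
N_K:=N\otimes_{\widehat A}K\ \ne\ 0.$$

Write $R=\Spec C$, and let $\gamma\colon t^*M\to s^*M$ be the
isomorphism expressing that $M$ comes from $\X$. It maps $t^*M_n$ onto
$s^*M_n$ for all $n$. Restricting $\gamma$ to $F=F_v$ and composing
with $\lambda$, we get a surjection of $\cO_F$-modules
$$\theta\colon\ t^*M|_F\ \longrightarrow\ N_K\otimes_K\cO_F.$$
We claim that
\begin{equation}\label{vanish}
\theta(t^*m)=0\ \mbox{ in a neighbourhood of $\varepsilon(v)$,
for every } m\in M'.
\end{equation}

Let $J\subset C$ be the ideal of $\varepsilon(U)$ and fix $j\ge1$. We
regard $C/J^j$ as an $A$-module by means of $s$. It is finitely
generated, so $N\otimes_AC/J^j$ is a finite $\widehat A$-module. By
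(\ref{inside}), the image of $\gamma(t^*m)$ in this module lies in the
image of $N_n\otimes_AC/J^j$ for every $n$. Now $\bigcap_nN_n=0$ and
$\widehat A$ is a complete local ring, so by Chevalley's lemma
\cite{Ch} each $\m^iN$ contains some $N_n$. Hence the image of
$\gamma(t^*m)$ lies in $\bigcap_i\m^i(N\otimes_AC/J^j)=0$. Since $J$
generates the maximal ideal $\mathfrak n$ of $\varepsilon(v)$ in
$K[F]$, it follows that $\theta(t^*m)$ vanishes modulo
$\mathfrak n^j$. This holds for every $j$, and Krull's intersection
theorem gives (\ref{vanish}).

We first apply (\ref{vanish}) to generators of $\mathfrak aM$. As
$\theta$ surjects onto a non-zero free module, $t^*\mathfrak a$
vanishes near $\varepsilon(v)$. So $t$ maps a neighbourhood of
$\varepsilon(v)$ in $F$ into $\Omega_K$. By
Proposition~\ref{groupoid}(iii) this neighbourhood is contained in
finitely many fibres of $t$, each of dimension $\dim G_y$.
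Proposition~\ref{groupoid}(i) now shows that $\dim G_y\ge d$. Thus
$\eta\in Z$, and $H_y$ is reductive.

Next we restrict (\ref{vanish}) to the subscheme $G_y\subset F$, on
which $\gamma$ is the action of $G_y$ on $\M(y)$. By
Proposition~\ref{groupoid}(ii), $\rho_v(T)$ is a maximal torus of
$G_y$, and the corresponding subspace $\M(y)_{\ne0}$ is spanned by the
image of $M_{\ne0}$. For $m\in\M(y)_{\ne0}$ the function
$g\mapsto\lambda(gm)$ therefore vanishes on an open subscheme of $G_y$
containing the identity. It then vanishes on $G_y^\circ$, which is
irreducible and has no embedded points. So the $G_y^\circ$-submodule
$W$ generated by $\M(y)_{\ne0}$ lies in $\ker\lambda$, and
$W\ne\M(y)$.

Finally, $\M(y)/W$ is the largest quotient $G_y^\circ$-module on which
$H_y$ acts trivially. The group $G_y(K)$ normalises both $G_y^\circ$
and $H_y$, so it preserves $W$. Hence $W$ is a $G_y$-submodule, and
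$\M$ is not moving at $\eta$.
\end{proof}

\subsection{}\label{plus}
We can now construct the centres of our blow-ups.

\begin{theorem}
Every coherent sheaf $\M$ on $\X$ has a largest moving coherent
subsheaf $\M^+$. The quotient $\M/\M^+$ is supported in $Z$, and the
formation of $\M^+$ commutes with the base changes of
Theorem~{\em\ref{main}(v)}.
\end{theorem}
\begin{proof}
We first find a moving subsheaf $\M^+$ such that $\M/\M^+$ has a finite
filtration whose quotients are elementary at points of $Z$. Let
$\Sigma(\M)\subset Z$ be the set of points at which $\M$ is not moving.
By Lemma~\ref{spread}, every generic point of the closure
$\overline{\Sigma(\M)}$ belongs to $\Sigma(\M)$. We argue by noetherian
induction on this closure. If it is empty, take $\M^+=\M$.

Otherwise let $z$ be one of its generic points, and put $\M_0=\M$. As
long as $\M_n$ is not moving at $z$, Lemma~\ref{elem}(i) provides a
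subsheaf $\M_{n+1}$ with $\M_n/\M_{n+1}$ non-zero and elementary at
$z$. If this went on for ever, Proposition~\ref{key} would give a point
of $\Sigma(\M)$, different from $z$, which specialises to $z$. This
contradicts the choice of $z$. So some $\M_n$ is moving at $z$.

Since $\M_n$ and $\M$ agree outside $\overline z$, we have
$\overline{\Sigma(\M_n)}\subset\overline{\Sigma(\M)}$. If the former
set contained $z$, then $z$ would be one of its generic points and
would belong to $\Sigma(\M_n)$. Hence the inclusion is strict, and the
induction hypothesis for $\M_n$ gives the required subsheaf $\M^+$.

Let $f$ be as in Lemma~\ref{elem}(ii). Then $f^*\M^+$ is a moving
subsheaf of $f^*\M$, because $f$ is flat and preserves stabilisers.
Suppose that a moving subsheaf of $f^*\M$ has non-zero image in
$f^*(\M/\M^+)$, and take the smallest term of the pulled-back
filtration which contains this image. We obtain a non-zero moving
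subsheaf of $f^*\N$ for some elementary $\N$, contrary to
Lemma~\ref{elem}(ii). So $f^*\M^+$ is the largest moving subsheaf of
$f^*\M$. The case $f={\rm id}$ completes the proof.
\end{proof}

\begin{corollary}
The ideal $\cO_\X^+$ defines a closed substack whose support is exactly
$Z$.
\end{corollary}
\begin{proof}
The support lies in $Z$ by the theorem. Outside the support the fibre
of $\cO_\X^+$ is the trivial one-dimensional module, which is
impossible at a point of $Z$.
\end{proof}

\section{Reduction of stabilisers}\label{reduction}

\subsection{}\label{step}
Keep the notation of Subsection~\ref{Z}, and let $\X^{(1)}$ be the
saturated blow-up of $\X$ in the ideal $\I=\cO_\X^+$. If
$Z=\emptyset$, then $\X^{(1)}=\X$.

\begin{lemma}
Let $x'$ be a geometric point of $\X^{(1)}$ whose image $x$ lies in
$Z$. Then $G_{x'}$ is a proper closed subgroup scheme of $G_x$. If
$H_x$ is normal in $G_x$, then $\dim G_{x'}<d$.
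\end{lemma}
\begin{proof}
As $\X^{(1)}\to\X$ is representable and separated, $G_{x'}$ is a closed
subgroup scheme of $G_x$. If $\dim G_{x'}<d$ there is nothing to prove,
so suppose that $H_x\subset G_{x'}$.

Let $L$ be the fibre of $\cO(1)$ at $x'$. The tautological surjection
$\I(x)\to L$ is $G_{x'}$-equivariant. By the definition of the
saturated blow-up, $L^{\otimes n}$ contains a non-zero
$G_{x'}$-invariant vector for some $n>0$. So $H_x$ acts on $L$ through
a character of finite order. Being smooth and connected, it acts
trivially. If $G_{x'}=G_x$, this contradicts the fact that $\I$ is
moving. If $H_x$ is normal in $G_x$, then the $H_x$-coinvariants of
$\I(x)$ form a non-zero quotient $G_x$-module, and we reach the same
contradiction.
\end{proof}

\subsection{}\label{stop}
By Lemma~\ref{sat}, $\X^{(1)}$ again has an adequate moduli space, and
its stabilisers have dimension at most $d$. So we may put
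$\X^{(0)}=\X$ and $\X^{(i+1)}=(\X^{(i)})^{(1)}$, keeping $d$ fixed.

\begin{proposition}
For $i$ sufficiently large, all stabilisers of $\X^{(i)}$ have
dimension less than $d$.
\end{proposition}
\begin{proof}
Choose a smooth surjection $B\to\X$ from an affine scheme. Let $Z_i$ be
the closed subset of the noetherian scheme $\X^{(i)}\times_\X B$ lying
over the points of $\X^{(i)}$ with stabiliser of dimension $d$. Then
$Z_{i+1}$ maps to $Z_i$. In the constructible topology the $Z_i$ are
compact Hausdorff spaces and these maps are continuous. If no $Z_i$ is
empty, their inverse limit is therefore non-empty.

Take a point of the limit, and let $K$ be an algebraic closure of the
union of the corresponding residue fields. We obtain compatible
geometric points $x_i\colon\Spec K\to\X^{(i)}$ with $\dim G_{x_i}=d$.
By Lemma~\ref{step}, the $G_{x_i}$ form an infinite strictly decreasing
chain of closed subschemes of the noetherian scheme $G_{x_0}$. This is
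impossible.
\end{proof}

\subsection{}\label{proofs}
We now prove the results stated in Subsections~\ref{main}
and~\ref{git}.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\X_i$ has been constructed. If all its stabilisers have
dimension at most $e$, we stop. Otherwise let $d$ be their largest
dimension, let $\cC_i$ be defined by the ideal $\cO_{\X_i}^+$ for this
$d$, and let $\X_{i+1}$ be the saturated blow-up with centre $\cC_i$.
No choices are involved. By Proposition~\ref{stop} each value of $d$
occurs only finitely often, so the process ends. Part (i) is
Corollary~\ref{plus}, part (ii) is Lemma~\ref{step}, and part (iii)
follows from the construction and Theorem~\ref{alper}(iv).

For (iv), let $\mathcal E_i\subset\X_i$ be the sum of the total
transforms of the exceptional divisors of the first $i$ steps. It is an
effective Cartier divisor. By Lemma~\ref{sat} and induction,
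$\X_i\setminus\mathcal E_i$ is the preimage of an open subspace
$O_i\subset Y$ over which $\X_i\to\X$ and $Y_i\to Y$ are isomorphisms.
Here $O_0=Y$ and $O_{i+1}=O_i\setminus\pi_i(\cC_i)$. Each $\cC_i$ maps
into $\X_{>e}$, so $Y^\circ\subset O_n$. The opposite inclusion follows
from (iii). Projectivity is part of Lemma~\ref{sat}.

For fixed $d$, the operation $\X\mapsto\X^{(1)}$ commutes with flat
base change by Theorem~\ref{plus} and Lemma~\ref{sat}. Its centre is
empty exactly when there is no stabiliser of dimension $d$. This proves
(v).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{git}]
Apply Theorem~\ref{main} to $\X=[P^{ss}/G]$ with $e=0$, and put
$\widetilde P=\widetilde\X\times_\X P^{ss}$. In this case
$\X^\circ=[P^s/G]$. The space $Y_n$ is projective over $P^{ss}\gq G$,
hence over $\Lambda$. The morphism $\widetilde\X\to Y_n$ is proper by
parts (i) and (iv) of Theorem~\ref{alper}. The other assertions are
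contained in parts (iii)--(v) of Theorem~\ref{main}.
\end{proof}

\subsection{}\label{fixed}
In the presence of fixed points the centre has the expected
description.

\begin{proposition}
Let $G$ be a smooth affine group of dimension $d\ge1$ over an
algebraically closed field, with $G^\circ$ reductive. Let $G$ act on an
affine scheme $\Spec A$ of finite type, and put $\X=[\Spec A/G]$. Then
$\cO_\X^+$ is the ideal of the fixed point scheme of $G^\circ$.
\end{proposition}
\begin{proof}
Let $A'$ be the $G^\circ$-submodule of $A$ generated by $A_{\ne0}$, for
some maximal torus. It is the smallest submodule such that $G^\circ$
acts trivially on the quotient, so it generates the ideal $I$ of the
fixed point scheme. The set $Z$ consists of the $G^\circ$-fixed points,
and $H_x=G^\circ$ at each of them. The fibre of $I$ at such a point is
spanned by the image of $A'$, which has no non-zero trivial quotient.
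Hence $I$ is moving. As $G^\circ$ acts trivially on $A/I$, no non-zero
subsheaf of $A/I$ is moving. So $I$ contains every moving ideal.
\end{proof}

\begin{rmk}
Over an algebraically closed field of characteristic zero, $\X$ has the
form $[\Spec A/G_x]$ \'etale locally on $Y$ around the image of any
closed point $x$; see \cite{AHR1}. By the proposition and
Theorem~\ref{plus}, our centre is then the substack $\X^{\max}$ of
\cite{ER}. If $\X$ is irreducible and has a stable point, and $e$ is
the dimension of the generic stabiliser, our sequence is therefore that
of Edidin and Rydh. In the situation of Subsection~\ref{kirwan} it is
Kirwan's.
\end{rmk}

\section{Smooth centres and resolution of singularities}
\label{resolution}

\subsection{}\label{forms}
In this section $k$ is algebraically closed of characteristic $p>0$ and
$G=\SL_2$. Let $E$ be the $G$-module of binary forms of degree $2p-2$
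in the variables $a,b$. For $h\in E$ let $c(h)$ be the coefficient of
$a^{p-1}b^{p-1}$ in $h$. Since $\binom{j}{p-1}\equiv0\pmod p$ for
$p\le j\le2p-2$, the linear function $c$ is invariant under both root
subgroups, hence under $G$. On the other hand $E^G=0$. As $G$ has no
non-trivial characters, it has no fixed point in the projective space
of lines in $E^r$, for any $r$. We use the non-split surjection
$c\colon E\to k$ to produce singular fixed point schemes; cf.\
\cite{FN}.

Let $Q$ be a smooth variety with trivial $G$-action, let $L$ be a line
bundle on $Q$, and let $f_1,\dots,f_r$ be sections of $L$. Inside the
total space of $E^r\otimes L$ define
$$V(Q,L)=\big\{(q,h_1,\dots,h_r)\ \big|\ h_j\in E\otimes L_q,\ \
c(h_j)=f_j(q)\ \mbox{ for all } j\big\}.$$
This is an affine bundle over $Q$, and so it is a smooth $G$-variety.
Its fixed point scheme is given by $h_1=\dots=h_r=0$, and is thus the
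zero scheme of $f_1,\dots,f_r$ in $Q$.

Suppose that the $f_j$ are not all zero, and let $C$ be a smooth closed
subscheme of their zero scheme. Let $Q'=\Bl_CQ$, with exceptional
divisor $D$, and let $L'$ be the pull-back of $L$ twisted by
$\cO(-D)$. The $f_j$ pull back to sections of $L'$, so $V(Q',L')$ is
defined.

\begin{lemma}
The variety $V(Q',L')$ is isomorphic to a $G$-stable open subset of
$\Bl_CV(Q,L)$ which contains all the $G$-fixed points.
\end{lemma}
\begin{proof}
The isomorphism will be canonical, so we may assume that $Q$ is affine
and $L$ is trivial. The ideal of $C$ in $V(Q,L)$ is generated by its
ideal $I_C$ in $Q$ together with the coefficients of the $h_j$. Let
$V^\flat$ be the open subset of the blow-up on which $I_C$ generates
the exceptional ideal.

Under the natural morphism $V(Q',L')\to V(Q,L)$ the ideal of $C$ pulls
back to the invertible ideal generated by $I_C$. This gives a morphism
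$V(Q',L')\to V^\flat$. Conversely, $I_C$ becomes invertible on
$V^\flat$, so that $V^\flat$ maps to $Q'$, and there the $h_j$ are
divisible by a local equation of $D$. This gives the inverse morphism.

At every point outside $V^\flat$ the coefficients of the $h_j$ generate
the exceptional ideal. So the complement of $V^\flat$ maps
equivariantly to the projective space of lines in $E^r$, and it has no
fixed point.
\end{proof}

\subsection{}\label{last}
It remains to compare the two kinds of blow-up. By a saturated blow-up
of a $G$-variety we mean the one induced by a saturated blow-up of its
quotient stack.

\begin{proof}[Proof of Theorem~\ref{smooth}]
Choose generators $f_1,\dots,f_r$ of $\ff$ with $r\ge2$, and put
$V=V(Q,\cO_Q)$. Part (i) was observed above. Take a point of $V$ with
$h_1\ne0$. Adding to $h_2$ a general linear combination of $a^{2p-2}$
and $b^{2p-2}$, we may arrange that $h_1$ and $h_2$ have no common
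root. The resulting point is stable by the Hilbert--Mumford criterion
\cite{MFK}.

For (ii), note first that every $G$-fixed point of the ordinary blow-up
of $V_i$ belongs to the saturated blow-up. Indeed, such a point gives
an equivariant graded surjection from the Rees algebra onto a
polynomial ring $k[\xi]$. The action on $k[\xi]$ is trivial, since $G$
has no non-trivial characters. By adequacy a power of $\xi$ lifts to an
invariant local section, which we may take to be homogeneous.

We now construct $Q_i$ and invertible ideals
$L_i\supset\ff\cO_{Q_i}$ such that the fixed loci of $V_i$ and of
$V(Q_i,L_i)$ have isomorphic $G$-stable open neighbourhoods. Start with
$L_0=\cO_Q$. At stage $i$ the centre $C_i$ of $V_{i+1}\to V_i$ is
identified with a smooth closed subscheme of the zero scheme of the
sections $f_j$ of $L_i$. In particular, it lies over the zero set of
$\ff$. Let $Q_{i+1}=\Bl_{C_i}Q_i$ and $L_{i+1}=L_i'$. Blowing up
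commutes with restriction to open subsets, and fixed points map to
fixed points. So Lemma~\ref{forms} and the previous paragraph give the
required property for $i+1$. As $V_n^G$ is empty, the sections $f_j$
generate $L_n$. Thus $\ff\cO_{Q_n}=L_n$ is invertible.

Finally, suppose that $\ff$ is prime, and let $\zeta\in Q$ be the
corresponding point. As long as the centres do not meet the fibre over
$\zeta$, the morphism $Q_i\to Q$ is an isomorphism over a neighbourhood
of $\zeta$, and $L_i$ is the unit ideal there. Since
$L_n=\ff\cO_{Q_n}$, there is a first $i$ for which $C_i$ meets this
fibre. The component of $C_i$ through the point above $\zeta$ is smooth
and lies over $\Spec k[Q]/\ff$. It therefore maps to $\Spec k[Q]/\ff$
by a projective birational morphism.
\end{proof}

\begin{rmk}
In \cite{ER} the centres are also shown to be smooth over any base over
which $\X$ is smooth. For adequate moduli spaces this is false, however
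the centres are chosen within the locus of maximal stabiliser
dimension. Take $Q=\mathbb A^1$ and let $\ff$ be the ideal of the
origin. Then $[V/G]$ is smooth over $\mathbb A^1$, whereas that locus
is a single point.
\end{rmk}

\end{document}
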